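# On the Local Isometric Embedding in $\mathbb R^6$ of 3-Manifolds at Zeros of the Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schlaefli's local embedding problem in dimension three. It is shown that for every large $k$ there is a Riemannian metric of class $C^{2k-20}$ with no local isometric immersion of class $C^k$ into $\mathbb R^6$. We also construct a $C^\infty$ metric for which the linearized system fails to be locally solvable at every smooth local isometric immersion into $\mathbb R^6$.

## 1. Introduction

How smooth must a Riemannian 3-manifold be in order that each point have a neighborhood isometric to a $C^k$ submanifold of $\mathbb R^6$? Schlaefli [23] conjectured that $n$-dimensional metrics can be realized locally in $\mathbb R^{n(n+1)/2}$, and Janet [10] and Cartan [3] proved this for analytic metrics. We show that in dimension three no fixed number of extra derivatives is enough.

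For surfaces, embeddings have been found under conditions on the zeros of the curvature, for example by Lin [11], [12] and by Han and Khuri [8]. Pogorelov [21] gave a counterexample of class $C^{2,1}$. A smooth counterexample was obtained recently by OpenAI [20], and Luo and Wang [14] excluded even $C^2$ immersions. By contrast, Long [13] has proven that every smooth 4-manifold embeds locally in $\mathbb R^{10}$, by inverting the linearized system with a fixed loss of derivatives. For $n\ge5$ see Yang and Wang [25].

In dimension three, Bryant, Griffiths and Yang [2] found smooth embeddings where the Einstein tensor has rank at least two. Nakamura and Maeda [19] and Goodman and Yang [6] required only that the curvature tensor be nonzero (see also [4], [9]), and Poole [22] treated zeros of first order. These results are obtained by solving the linearized system and applying a Nash–Moser iteration. At a general zero of the curvature we prove the following.

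**Theorem 1.1.** *For each integer $k\ge30$ there is a Riemannian metric $g\in C^{2k-20}$ on $\mathbb R^3$ such that no neighborhood of the origin admits a $C^{k-1,1}$ isometric immersion into $\mathbb R^6$. Away from the origin $g$ is $C^\infty$ and its curvature tensor has no zeros.*

Write $\gamma(u)=(\partial_iu\cdot\partial_ju)$ for the metric induced by $u$, and denote the linearization of $\gamma$ by
$$\mathcal L_uw=(\partial_iu\cdot\partial_jw+\partial_ju\cdot\partial_iw).$$

**Theorem 1.2.** *There is a $C^\infty$ Riemannian metric $g$ on $\mathbb R^3$ with the following property. For every smooth isometric immersion $u$ of a neighborhood of the origin into $\mathbb R^6$, there is a smooth symmetric tensor $f$ such that $\mathcal L_uw=f$ has no smooth solution on any neighborhood of the origin.*

**Remark 1.1.** *By Theorem 1.1, any general local embedding theorem in $\mathbb R^6$ must give up asymptotically at least half of the derivatives of the metric. By [19], the origin is the only point of this example without a smooth local embedding.*

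**Remark 1.2.** *We do not decide whether every $C^\infty$ metric has a smooth local embedding in $\mathbb R^6$. Theorem 1.2 shows that this cannot be proven by finding an embedding at which the linearized system is locally solvable. Our nonlinear argument stops near $2k$ derivatives because this is the regularity of its quadratic error.*

The obstruction comes from the bicharacteristic flow. For a generic flat immersion the characteristic curve of $\mathcal L_u$ is a triangle. We show that a suitable small curvature creates, near one vertex, a source and a sink joined by a bicharacteristic. We call this configuration a *trap*. Regularity spreads from both ends of a trap, which is incompatible with a singularity of the metric placed in the middle. It then remains to exclude the nongeneric immersions. Four preliminary perturbations do this, each removing one type of degeneracy.

Several ideas come from earlier work. The reduction to a $3\times3$ system is from [2]. The estimate at a source or sink is Melrose's radial estimate [15], [24], [5], for which a paradifferential version appears in [7]. A single singular point of this kind is used to prove existence in [4]. For surfaces, Luo and Wang [14] obtain a contradiction from regularity arriving from two sides, and Nadirashvili and Yuan [18] use a patch of curvature to force a nonzero second fundamental form.

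Section 2 puts the linearized system in normal form. In §3 we show that a trap obstructs solvability, and in §4 we construct traps. Degenerate immersions are treated in §5, and the theorems are proven in §6. The facts needed from paradifferential calculus are collected in the appendix.

## 2. The Linearized Normal Form

Fix $k\ge30$, put $m=2k-20$, and let $g_0$ be the Euclidean metric. Balls are closed, and we identify $C^{k-1,1}$ with $W^{k,\infty}$. The Gauss equation is
$$R(X,Y,Z,W)=II(X,Z)\cdot II(Y,W)-II(X,W)\cdot II(Y,Z).$$

A *flat jet* is a pair $J=(E,B)$. Here $E:\mathbb R^3\to\mathbb R^6$ is a linear isometry, and $B$ is a symmetric bilinear form with values in $E(\mathbb R^3)^\perp$ which satisfies the Gauss equation with $R=0$. If $\gamma(u)-g_0$ vanishes to third order at $x$, then $j^2u(x)=(Du,D^2u)(x)$ is a flat jet. The *rank* of $J$ is the dimension of the span of the values of $B$. A *null vector* is a vector $T\ne0$ with $B(T,\cdot)=0$.

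A theorem of Cartan [17, Theorem 1] states that if there is no null vector, then in some basis
$$B(\partial_i,\partial_j)=0\quad(i\ne j),\qquad B(\partial_i,\partial_i)\ \text{ are orthonormal}.\tag{2.1}$$
In this case we say that $J$ has *type* 4. Otherwise its type is its rank, which is $0,1,2$ or $3$. The type is lower semicontinuous.

Let $J$ have type 4, and use linear coordinates in which (2.1) holds. Then $g_0$ is constant but need not be diagonal. Below, $(i,j,l)$ denotes a permutation of $(1,2,3)$. If $j^2u$ is close to $J$, there are a frame $X_i=\partial_i+\sum_{j\ne i}t_{ij}\partial_j$ and small functions $a_i$ such that
$$II(X_j,X_l)=a_in_i,\qquad n_i:=II(X_i,X_i).\tag{2.2}$$
Indeed, these are nine equations in nine unknowns. Their derivative at $J$ is the invertible map $(t,a)\mapsto(t_{jl}B_{ll}+t_{lj}B_{jj}-a_iB_{ii})_i$. Hence $X_i$ and $a_i$ are smooth functions of $j^2u$, and the $n_i$ form a basis of the normal space.

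Let $\omega^i$ be the dual coframe, and write $\xi_i=\xi(X_i)$ for a covector $\xi$. Define
$$(\mathcal Vw)_j=X_ju\cdot w,\qquad (\mathcal Sf)_i=\tfrac{\mathrm i}{2}\big(f(X_j,X_l)-a_if(X_i,X_i)\big).$$

**Lemma 2.1.** *With constants depending only on $J$ and $|u|_{C^3}$,*
$$R(X_i,X_j,X_i,X_l)=a_i|n_i|^2-a_ja_l\,n_j\cdot n_l,\tag{2.3}$$
$$\omega^1(\nabla_{X_2}X_3)=-X_1a_1+O(|a|),\qquad \omega^1(\nabla_{X_3}X_2)=-X_1a_1+O(|a|).\tag{2.4}$$
*Moreover $\mathcal S\mathcal L_u=\mathcal P\mathcal V$, where $\mathcal P$ is a first order system with principal symbol*
$$\mathcal A=\begin{pmatrix}a_1\xi_1&-\xi_3/2&-\xi_2/2\\-\xi_3/2&a_2\xi_2&-\xi_1/2\\-\xi_2/2&-\xi_1/2&a_3\xi_3\end{pmatrix}.$$
*The operator $\Xi=(\mathcal P-\mathcal P^*)/2\mathrm i$ is multiplication by a matrix, and $\Xi_{11}=\frac32X_1a_1+O(|a|)$.*

*Proof.* Formula (2.3) is the Gauss equation. Next take $n_1$-components in the Codazzi equations
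$$(\nabla_{X_1}II)(X_2,X_3)=(\nabla_{X_2}II)(X_1,X_3)=(\nabla_{X_3}II)(X_1,X_2).$$
Modulo $O(|a|)$, they are $X_1a_1$, $-\omega^1(\nabla_{X_2}X_3)$ and $-\omega^1(\nabla_{X_3}X_2)$. This gives (2.4).

For the 1-form $v=du\cdot w$ we have
$$(\mathcal L_uw)(X,Y)=X(v(Y))+Y(v(X))-v(\nabla_XY+\nabla_YX)-2w\cdot II(X,Y).$$
By (2.2), $\mathcal S$ annihilates the last term. Therefore
$$(\mathcal Pv)_i=\tfrac{\mathrm i}{2}\big[X_jv_l+X_lv_j-2a_iX_iv_i-v(\nabla_{X_j}X_l+\nabla_{X_l}X_j-2a_i\nabla_{X_i}X_i)\big].$$
The principal symbol is $\mathcal A$, which is real and symmetric. By (2.4), $\mathcal P_{11}=-\mathrm i a_1X_1+\mathrm i(X_1a_1)+O(|a|)$, and the formula for $\Xi_{11}$ follows. Q.E.D.

We assume $|a|<1/4$ and work in the cone $\Gamma=\{|\xi_2|+|\xi_3|<\xi_1\}$, where the lower $2\times2$ block of $\mathcal A$ is invertible. There is a unique real vector $e(x,\xi)=(1,e_2,e_3)^T$ for which $\mathcal Ae$ has the form $(p,0,0)^T$. One finds
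$$p=e^T\mathcal Ae=a_1\xi_1+\frac{\xi_1\xi_2\xi_3+a_2\xi_2^3+a_3\xi_3^3}{\xi_1^2-4a_2a_3\xi_2\xi_3}.\tag{2.5}$$
With $\eta=(|\xi_2|+|\xi_3|)/\xi_1$ we have $e_2,e_3=O(\eta)$. Consequently
$$s:=e^T\Xi e=\tfrac32X_1a_1+O(|a|+\eta).\tag{2.6}$$
The absolute constant $3/2$, which comes from the Codazzi equations, is what allows one value of $k$ to work for all immersions.

## 3. Linear Theory in the Presence of a Trap

Let $H_p$ be the Hamilton field of $p$. Since $p$ is homogeneous of degree one, $H_p$ acts on the cosphere bundle.

**Definition 3.1.** An immersion $u$ has a *trap* at $x_*$ in a ball $D$ if, over an open subset of $D$ on which (2.2) is defined, there are the following objects in $\Gamma$:

- an integral curve $c(t)$, $|t|\le T$, of $H_p$ in $\{p=0\}$, with $c(0)=(x_*,\xi_*)$;
- a smooth positive function $\Lambda$, homogeneous of degree one;
- smooth functions $V_\pm$, homogeneous of degree zero, defined on open cones in which $\{V_\pm\le1\}$ has compact base.

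The sets $\{V_\pm\le1\}$ must not meet the fiber over $x_*$, and we require:

**(T1)** $\partial_\xi p(c(0))\ne0$, the point $c(t)$ lies over $x_*$ only when $t=0$, and $V_\pm(c(\mp T))<1/4$;

**(T2)** $\pm H_pV_\pm>0$ on $\{1/4\le V_\pm\le1\}$;

**(T3)** $\mp H_p\log\Lambda>|s|/2$ on $\{V_\pm\le1\}$.

A constant symmetric tensor $f_0$ *exposes* the trap if $e(c(0))^T\mathcal S(x_*)f_0\ne0$.

Having a trap at $x_*$ exposed by $f_0$ is an open condition on $u$ in $C^5(D)$. Indeed, since $\partial_\xi p\neq0$, the perturbed symbol has a zero over $x_*$ near $\xi_*$. The new curve stays close to $c$, and it leaves $x_*$ with nonzero velocity. The remaining conditions are strict inequalities on compact sets.

In what follows $T_{\mathcal Q}$ is the paradifferential operator with the symbol of $\mathcal Q$, and (A1)–(A4) refer to the appendix. All functions and coefficients are cut off outside a neighborhood of the base of the trap.

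**Theorem 3.1.** *Let $u\in C^{\rho+2}$, with $\rho>20$ not an integer, have a trap at $0$ exposed by $f_0$. Let $\beta\in\frac12+\mathbb Z$ satisfy $k\le\beta\le k+\rho-16$, and suppose that $f-|x|^\beta f_0$ is smooth. Then there is no $v\in H^k$ such that*
$$T_{\mathcal P}v-T_{\mathcal S}f\in H^{\beta+5}\tag{3.1}$$
*near the base of the trap.*

*Proof.* Suppose that $v$ exists. We first determine its regularity along $c$.

Split the symbol of $\mathcal P$ into the entry $\mathcal P_{11}$, a row $\mathbf r$, a column $\mathbf c$, and a $2\times2$ block $\mathcal D$, which is elliptic in $\Gamma$. Put
$$q=\mathcal P_{11}-\mathbf r\#\mathcal D^{-1}\#\mathbf c,\qquad \mathbf e=(1,-\mathcal D^{-1}\#\mathbf c)^T.$$
Then $q=\mathbf e^*\#\mathcal P\#\mathbf e$. Hence $q$ has principal symbol $p$, and $(q-q^*)/2\mathrm i$ has principal symbol $s$.

Apply the operator with symbol $(1,-\mathbf r\#\mathcal D^{-1})$ to (3.1). Since $f\in H^{\beta+5/4}$ and $f$ is smooth away from $0$, (A1) and (A2) show that in $\Gamma$ the function $T_qv_1$ is microlocally $H^{\beta+5/4}$, and is microlocally $H^{\beta+5}$ over $x\ne0$.

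By Lemma 7.1, $v_1$ is microlocally $H^{\beta+4}$ at both ends of $c$. By (T1) and (A3), this regularity propagates toward $c(0)$ from both sides. The last two rows of (3.1) give the same regularity for $v_2$ and $v_3$. Thus
$$v\in H^{\beta+4}\ \text{ at }c(t),\ t\ne0,\qquad v\in H^{\beta+5/4}\ \text{ at }c(0).\tag{3.2}$$

Next we construct a test function by geometric optics. Let $n=[\rho]$. Near $0$, solve $p(x,d\varphi)=0$ with $\varphi\in C^n$, $\varphi(0)=0$ and $d\varphi(0)=\xi_*$. The vector field $Y=\partial_\xi p(x,d\varphi)$ is nonzero, and its integral curve through $0$ lifts by $d\varphi$ to $c$.

The symmetric matrix $\mathcal A(x,d\varphi)$ has kernel spanned by $e=e(x,d\varphi)$. For a scalar function $\alpha$, the expression $e^T\mathcal P^*(\alpha e)$ equals $-\mathrm iY\alpha$ plus a multiple of $\alpha$. We may therefore solve
$$\mathcal Ab_0=0,\qquad \mathcal Ab_1=-\mathcal P^*b_0,\qquad \mathcal Ab_2=-\mathcal P^*b_1,\qquad b_0(0)=e(0),$$
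by integrating two transport equations along $Y$. The $b_j$ may be taken to vanish outside a thin tube around the integral curve. They are of class $C^{n-2}$, $C^{n-4}$ and $C^{n-5}$ respectively.

Let $\chi$ cut off a short piece of the tube, with $\chi=1$ on its middle part, and set
$$\sigma=\chi e^{\mathrm i\lambda\varphi}(b_0+\lambda^{-1}b_1+\lambda^{-2}b_2).$$
Then
$$\mathcal P^*\sigma=e^{\mathrm i\lambda\varphi}(d_0+\lambda^{-2}d_1),$$
where $d_0,d_1$ are bounded in $C^r$ with $r=n-6$, and $d_0$ is supported near the two ends of the piece. By (3.2), if the piece is short and the tube is thin enough, then on the graph of $d\varphi$ the function $v$ is microlocally $H^{\beta+4}$ over $\operatorname{supp}d_0$ and $H^{\beta+5/4}$ over $\operatorname{supp}\sigma$.

Let $\Delta=\psi(D/\lambda)$, where $\psi\in C_c^\infty(\mathbb R^3\setminus0)$ equals one on an annulus containing the values of $d\varphi$ in its interior. Let $\widetilde\Delta$ be the same type of operator for a sufficiently larger annulus.

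If $d$ is bounded in $C^r_c$, then $r$ integrations by parts show that the part of $e^{\mathrm i\lambda\varphi}d$ microlocalized away from the graph of $\lambda\,d\varphi$ over $\operatorname{supp}d$ is $O(\lambda^{3-r})$ in $H^1$. In particular $\|\sigma-\Delta\sigma\|_{H^1}=O(\lambda^{3-r})$. Moreover, if $v$ is microlocally $H^\ell$ on that graph, then
$$|(\widetilde\Delta v,e^{\mathrm i\lambda\varphi}d)|\le C(\lambda^{-\ell}+\lambda^{3-r-k}).$$
Note that $k+r-3>\beta+5$. Using (A4) we obtain
$$(T_{\mathcal P}v,\Delta\sigma)=(\widetilde\Delta v,\mathcal P^*\sigma)+O(\lambda^{-\beta-5})=O(\lambda^{-\beta-13/4}).\tag{3.3}$$

In the same way,
$$(T_{\mathcal S}f,\Delta\sigma)=(\widetilde\Delta f,\mathcal S^*\sigma)+O(\lambda^{-\beta-5}).$$
Away from the origin, the Fourier transform of $|x|^\beta$ is a nonzero multiple of $|\xi|^{-\beta-3}$. Hence
$$\widetilde\Delta f=\lambda^{-\beta}K(\lambda x)f_0+O(\lambda^{-\infty}),$$
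where $K$ is a Schwartz function with $\widehat K(\xi_*)\ne0$. Rescaling $x$ by $\lambda$ gives
$$(T_{\mathcal S}f,\Delta\sigma)=\lambda^{-\beta-3}\big(\widehat K(\xi_*)\,e(0)^T\mathcal S(0)f_0+o(1)\big).\tag{3.4}$$
By (3.1), the left sides of (3.3) and (3.4) differ by $O(\lambda^{-\beta-5})$. This is impossible for large $\lambda$, since $f_0$ exposes the trap. Q.E.D.

**Corollary 3.1.** *Let $u\in W^{k,\infty}(D)$ have a trap at $x_*$ exposed by $f_0$. Then $\gamma(u)-t|x-x_*|^{m+1/2}f_0$ is not smooth on $D$ for any $t\ne0$.*

*Proof.* Take $\rho=k-5/2$ and $\beta=m+1/2$, and put $v=T_{\mathcal V}u\in H^k$. By the paraproduct formula in (A2),
$$T_{\mathcal L_u}u-\gamma(u)\in H^{2k-4}.$$
Since $\mathcal S\mathcal L_u=\mathcal P\mathcal V$, (A1) yields $T_{\mathcal P}v-T_{\mathcal S}\gamma(u)\in H^{2k-4}$ near the base of the trap. As $\beta+5\le2k-4$ and $k\le\beta\le k+\rho-16$, Theorem 3.1 applies with $f=\gamma(u)$. Q.E.D.

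## 4. The Construction of Traps

Given a flat jet $J$, numbers $M,\theta>0$, a ball $D$ and a tensor $h$, call $u$ *admissible* if on $D$
$$\gamma(u)=g_0+h,\qquad \|u\|_{W^{k,\infty}}\le M,\qquad |j^2u-J|<\theta.$$

**Theorem 4.1.** *Let $J$ have type 4 and let $M>0$. There are $\theta>0$ and a tensor $f_0$ with the following property. Every ball $D$ carries tensors $h\in C_c^\infty(\operatorname{int}D)$, arbitrarily small in $C^\infty$, such that each admissible $u$ has a trap in $D$ at its center, exposed by $f_0$.*

*Proof.* Use the coordinates of (2.1), centered in $D$. Choose a homogeneous quartic $\psi$ with
$$\partial_2\partial_3\psi=q_0:=x_1^2+2x_2^2+5x_2x_3+2x_3^2.$$
With a cutoff $\chi$ equal to one near $0$, set
$$h=-2\varepsilon\chi\,(\psi-\mu^2x_2x_3)\,dx_1^2,\qquad f_0=dx_2\,dx_3.$$
We fix a small $\varepsilon>0$ and then let $\mu\to0$. The analysis takes place where $|x|\le C\mu$. The notation $O(\mu^j)$ refers to bounds in $C^2$ on bounded sets of the rescaled variables introduced below. Constants may depend on $\varepsilon$ and $M$, but not on $u$ or $\mu$.

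*Step 1: the rescaled symbol.* Modulo $O(\mu^6)$ the curvature is linear in $h$, so
$$R=\varepsilon\big(R^{(2)}(x)-\mu^2R^{(0)}\big)+O(\mu^6).$$
Here $R^{(2)}$ is quadratic in $x$, $R^{(0)}$ is constant, $R^{(2)}_{1213}=q_0$ and $R^{(0)}_{1213}=1$.

Regard (2.3) as a linear system for $a$, whose coefficient matrix is close to the identity. It gives $a=O(\mu^2)$, and then
$$a_1=\varepsilon(q(x)-\kappa\mu^2)+(\text{a cubic form in }(x,\mu))+O(\mu^4).$$
The quadratic form $q$ and the number $\kappa$ are obtained by evaluating $|n_1|^{-2}R^{(2)}$ and $|n_1|^{-2}R^{(0)}$ on the frame at $0$. They are within $O(\theta)$ of $q_0$ and $1$, independently of $\varepsilon$.

Choose linear coordinates $y$ such that $dy_1=\omega^1$, $X_2=\partial_{y_2}$ and $X_3=\partial_{y_3}$ at $0$. After adding multiples of $y_1$ to $y_2$ and $y_3$, we may assume
$$q=\alpha y_1^2+Q(y_2,y_3),$$
with $\alpha$ close to $1$. By (2.4), $\omega^1([X_2,X_3])(0)=O(\mu^2)$. We can therefore add a quadratic form to $y_1$ so that the linear Taylor coefficients of $X_2y_1$ and $X_3y_1$ are $O(\mu^2)$.

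Let $\zeta$ be dual to $y$, and rescale by
$$y=\mu Y,\qquad \zeta_b/\zeta_1=\mu\Pi_b\quad(b=2,3).$$
Then (2.5) becomes $p=\mu^2\zeta_1H(Y,\Pi)$, where
$$H=K+\varepsilon(\alpha Y_1^2-\kappa)+\mu H_1+O(\mu^2),\qquad K=\Pi_2\Pi_3+\varepsilon Q(Y_2,Y_3).$$
Here $H_1$ is a polynomial of degree at most three with bounded coefficients. Hamilton's equations are
$$\dot Y_b=H_{\Pi_b},\qquad \dot\Pi_b=-H_{Y_b}+\mu\Pi_bH_{Y_1},$$
$$\dot Y_1=\mu(H-\Pi\cdot H_\Pi),\qquad \frac{d}{dt}\log\zeta_1=-\mu H_{Y_1}.\tag{4.1}$$

*Step 2: averaging.* If $Q=2Y_2^2+5Y_2Y_3+2Y_3^2$, the substitution $Y_\pm=(Y_2\pm Y_3)/\sqrt2$ turns $K$ into
$$\tfrac12(\Pi_+^2+9\varepsilon Y_+^2)-\tfrac12(\Pi_-^2+\varepsilon Y_-^2).$$
Hence for small $\theta$, a linear change of $(Y_2,Y_3)$ and the dual change of $\Pi$ give
$$K=I_+-I_-,\qquad I_\pm=\tfrac12(\Pi_\pm^2+\nu_\pm^2Y_\pm^2),$$
with $\nu_+/\nu_-$ close to $3$.

In particular $j_+\nu_++j_-\nu_-$ stays away from zero for integers with $0<|j_+|+|j_-|\le3$. So any polynomial of degree at most three in $(Y_\pm,\Pi_\pm)$ is the sum of its average over the torus action generated by $I_\pm$, and the derivative of a polynomial along the flow of $K$.

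Put $I=I_++I_-$. By (4.1),
$$\dot Y_1=\mu\big[K-(\Pi_+^2-\Pi_-^2)+\varepsilon(\alpha Y_1^2-\kappa)\big]+O(\mu^2),$$
$$\dot I=\mu\big[\{H_1,I\}+2\varepsilon\alpha Y_1(\Pi_+^2+\Pi_-^2)\big]+O(\mu^2).$$
The two brackets have averages $\varepsilon(\alpha Y_1^2-\kappa)$ and $2\varepsilon\alpha Y_1I$. Subtracting the polynomial correctors, we obtain polynomials
$$Z=\sqrt{\alpha/\kappa}\,Y_1+O(\mu),\qquad \widehat I=I+O(\mu),$$
such that, with $\nu=\varepsilon\sqrt{\alpha\kappa}$,
$$\dot Z=\mu\nu(Z^2-1)+O(\mu^2),\qquad \dot{\widehat I}=2\mu\nu Z\widehat I+O(\mu^2).\tag{4.2}$$
Furthermore (4.1) and (2.6) give
$$H_p\log\zeta_1=-2\mu\nu Z+O(\mu^2),\qquad |s-3\mu\nu Z|\le C(\mu\sqrt I+\mu^2).\tag{4.3}$$

*Step 3: the source and the sink.* On a fixed large ball in $(Y,\Pi)$, put $\Lambda=\zeta_1$ and
$$V_\pm=d^{-2}\big((Z\mp1)^2+\widehat I\big).$$
Choose $d>0$ small, and then $\mu$ small. On $\{V_\pm\le1\}$ we have $Z=\pm1+O(d)$ and $I=O(d^2)$. Thus these sets avoid the fiber over $0$, and (4.3) gives (T3). By (4.2),
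$$d^2\dot V_\pm=2\mu\nu\big[(Z\mp1)^2(Z\pm1)+Z\widehat I\,\big]+O(\mu^2),$$
which gives (T2).

*Step 4: the connecting curve.* Let $c$ start at $Y=0$, $\Pi_-=0$, with $\Pi_+=\sqrt{2\varepsilon\kappa}+O(\mu)$ chosen so that $H=0$. Then $\partial_\xi p\ne0$ at $c(0)$. For any fixed $L$ and $|t|\le T=L/(\mu\nu)$, (4.2) and Gronwall's inequality yield
$$Z=-\tanh(\mu\nu t)+O(\mu),\qquad \widehat I=\varepsilon\kappa\cosh^{-2}(\mu\nu t)+O(\mu).$$
In particular $c$ stays in the fixed ball, and $V_\pm(c(\mp T))<1/4$ if $L$ is large.

It remains to check that $c$ does not return over $0$. On $[-T,T]$ we have $\dot Z\le-c_0\mu$ for some $c_0>0$. Since $Z(0)=O(\mu)$ and $Z-\sqrt{\alpha/\kappa}\,Y_1=O(\mu)$, it follows that $Y_1\neq0$ for $t_1\le|t|\le T$, where $t_1$ is independent of $\mu$. For $|t|\le t_1$,
$$\dot Y_1=-2\mu\varepsilon\kappa\cos^2(\nu_+t)+O(\mu^2).$$
Since $|\int_0^t\cos^2(\nu_+t')\,dt'|\ge c_1|t|$ with $c_1>0$, we get $Y_1\ne0$ for $0<|t|\le t_1$ as well. This proves (T1).

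Finally $e(c(0))=(1,0,0)^T+O(\mu)$, and $f_0(X_2,X_3)$ is bounded away from zero. So $f_0$ exposes the trap. Q.E.D.

## 5. Degenerate Immersions

We now treat the types $0,1,2,3$. In the first three cases the linearized system is overdetermined. Fix a nonzero $\chi\ge0$ in $C_c^\infty(\{|x|<1\})$. For large $\lambda$ put $r=\lambda^{-1+1/k}$, and let $B_r$ be the ball of radius $r$ about $0$.

**Lemma 5.1.** *Let $J$ have type $\tau\le2$. There are $\theta>0$, a covector $\xi$ and a symmetric matrix $\sigma_0$ with the following property. Put*
$$F_\lambda=\chi(x/r)\cos(\lambda\xi\cdot x)\,\sigma_0.$$
*Let $P$ be a smooth map into $\mathbb R^6$, with all derivatives bounded near $0$ independently of $\lambda$, and with $|j^2P(0)-J|<\theta$. Suppose that all wedge products of $4+\tau$ first and second derivatives of $P$ are $O(r^N)$ on $B_r$.*

*Then for large $\lambda$ there is a symmetric tensor $\sigma=e^{\mathrm i\lambda\xi\cdot x}b$, supported in $B_r$, such that*
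$$|\partial^\alpha b|\le C_\alpha r^{-|\alpha|},\qquad |\partial_i(\sigma^{ij}\partial_jP)|\le Cr^N,\qquad \Big|\int\sigma\cdot F_\lambda\Big|\ge cr^3 .$$

*Proof.* Choose $\tau$ second derivatives $P_c$ which, together with the $\partial_lP$, are uniformly independent for jets near $J$. Write
$$\partial_i\partial_jP=\Gamma_{ij}^l\partial_lP+\beta_{ij}^cP_c+\varrho_{ij},$$
where $\varrho_{ij}$ is orthogonal to these $3+\tau$ vectors. By hypothesis $\varrho=O(r^N)$ on $B_r$. Also
$$\partial_i(\sigma^{ij}\partial_jP)=(\mathcal G\sigma)^l\partial_lP+(\beta^c\cdot\sigma)P_c+\sigma\cdot\varrho,$$
where $(\mathcal G\sigma)^l=\partial_i\sigma^{il}+\Gamma^l_{ij}\sigma^{ij}$.

Let $T$ be a null vector of $J$, and choose $\xi$ with $\xi(T)\ne0$. At $J$ the forms $\beta^c$ are independent and annihilate $T$, whereas no nonzero symmetric product $\xi\odot v$ annihilates $T$. Thus the map
$$\mathfrak m:\ \sigma\mapsto(\sigma\xi,\ \beta^c\cdot\sigma)\in\mathbb R^{3+\tau}$$
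is onto at $J$. As $3+\tau<6$, its kernel contains some $\sigma_0\ne0$.

For small $\theta$, the map $\mathfrak m_x$ associated with $P$ has a smooth bounded right inverse $\mathfrak r_x$. The orthogonal projection $\sigma_0(x)$ of $\sigma_0$ onto $\ker\mathfrak m_x$ is close to $\sigma_0$. Set
$$b_0=\chi(x/r)\sigma_0(x),\qquad b_{j+1}=\mathfrak r_x(\mathrm i\lambda^{-1}\mathcal Gb_j,\,0),\qquad b=b_0+\dots+b_L.$$
Then $|\partial^\alpha b_j|\le C(\lambda r)^{-j}r^{-|\alpha|}$. Moreover $\beta^c\cdot\sigma=0$ and $\mathcal G\sigma=e^{\mathrm i\lambda\xi\cdot x}\mathcal Gb_L$. Since $\lambda r=\lambda^{1/k}$, the first two estimates hold for large $L$. The third holds because
$$\int\sigma\cdot F_\lambda=\tfrac12\int\chi(x/r)^2\,\sigma_0(x)\cdot\sigma_0+o(r^3).$$
Q.E.D.

**Theorem 5.1.** *Let $J$ have type $\tau\le3$ and let $M>0$. There is $\theta>0$ with the following property. Every ball $D$ carries tensors $h\in C_c^\infty(\operatorname{int}D)$, arbitrarily small in $C^m$, such that each admissible $u$ has type greater than $\tau$ at some point of $\operatorname{int}D\setminus\operatorname{supp}h$. If $\tau=3$, then $h$ may be taken arbitrarily small in $C^\infty$.*

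*Proof.* Let $D$ be centered at $0$. In each case we choose $h$, and then suppose that an admissible $u$ has type at most $\tau$ throughout $\operatorname{int}D\setminus\operatorname{supp}h$.

*The case $\tau\le2$.* Take $h=\lambda^{-m-1}F_\lambda$, so that $|h|_{C^m}=O(\lambda^{-1})$. The wedge products of $4+\tau$ first and second derivatives of $u$ are bounded in $W^{k-2,\infty}$ and vanish outside $B_r$. They are therefore $O(r^{k-2})$ on $B_r$.

Let $P$ be the Taylor polynomial of $u$ at $0$ of degree $k-1$, and let $w=u-P$. Then $|D^jw|\le Cr^{k-j}$ on $B_r$ for $j\le2$. Hence Lemma 5.1 applies to $P$ with $N=k-2$. Pair $\sigma$ with the identity
$$h+(g_0-\gamma(P))=\mathcal L_Pw+\gamma(w).$$
The polynomial $g_0-\gamma(P)$ contributes $O(\lambda^{-\infty})$, by repeated integration by parts. After one integration by parts, the right side contributes $O(r^{3+2k-2})$. Therefore
$$\lambda^{-m-1}\le Cr^{2k-2}\le C\lambda^{4-2k},$$
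where $C$ does not depend on $u$ or $\lambda$. This is false for large $\lambda$.

*The case $\tau=3$.* Let $D_1\subset D_2\subset D$ be small, distinct balls centered at $0$. Take $h=-t\phi g_0$ with $t>0$ small, where $\phi\ge0$ is smooth, supported in $D_1$, and positive at $0$. For small $\theta$, $u$ has type exactly 3 on the simply connected shell $\Omega=\operatorname{int}D_2\setminus D_1$.

On $\Omega$ there is thus a unit null field $T$, unique up to sign, with $|\nabla T|\le C_0=C_0(J,M)$. Since $D^2u$ has rank three, it is injective on the symmetric square of $T^\perp$.

Differentiating $D^2u(T,Y)=0$ shows that $D^2u(\nabla_XT,Y)$ is symmetric in $X$ and $Y$. Taking $Y=T$ gives $\nabla_TT=0$. For $X,Y\perp T$, injectivity gives $\nabla_XT\odot Y=X\odot\nabla_YT$. It follows that
$$\partial_iT_j=c(\delta_{ij}-T_iT_j),\qquad |c|\le C_0.$$
Equality of mixed partial derivatives then yields $\nabla c=-c^2T$. So $c$ vanishes either identically or nowhere. The unit vector $N=Du(T)$ satisfies $dN=c\,(du-N\,T\cdot dx)$.

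If $c\equiv0$, then $T$, $N$ and $u\cdot N-x\cdot T$ are constant on $\Omega$. In this case let $\ell$ be the line through $0$ in the direction $T$.

If $c\ne0$, then $x-T/c=x_0$ and $u-N/c=u_0$ are constant on $\Omega$, so that
$$|u-u_0|=|x-x_0|\ge1/C_0.$$
We may assume $\operatorname{diam}D_2<1/C_0$, and then $x_0\notin D_2$. In this case let $\ell$ be the line through $0$ and $x_0$.

In both cases, choose $x,x'\in\ell\cap\Omega$ on opposite sides of $D_1$. The identities above give $|u(x)-u(x')|\ge|x-x'|$. But the segment from $x$ to $x'$ has length less than $|x-x'|$ in the metric $g_0+h$, and its image under $u$ has the same length. This is a contradiction. Q.E.D.

## 6. The Iteration

Fix a ball $D$ and $M>0$. Let $\mathcal K$ be a set of maps $D\to\mathbb R^6$ with $W^{k,\infty}$ norm at most $M$, which is closed in $C^{k-1}$. Then $\mathcal K$ is compact in $C^{k-1}$, and so is
$$S(g)=\{u\in\mathcal K:\gamma(u)=g\}.$$
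We will repeatedly use the following consequence of compactness.

$(\ast)$ *If a $C^{k-1}$-open set contains $S(g)$, then it contains $S(g')$ for all $g'$ uniformly close to $g$. In particular, the condition $S(g)=\emptyset$ is open.*

**Proposition 6.1.** *Let $g$ be smooth on $D$ and equal to $g_0$ on an open set $W\subset\operatorname{int}D$. Suppose that each $u\in S(g)$ has type at least $\tau$ at some point of $W$. Then there is $h\in C_c^\infty(W)$ for which the following hold.*

*(i) If $\tau\le3$, each $u\in S(g+h)$ has type at least $\tau+1$ at some point of $W\setminus\operatorname{supp}h$.*

*(ii) If $\tau=4$, there are finitely many disjoint balls $D_i\subset W$ and tensors $f_i$, such that each $u\in S(g+h)$ has a trap in some $D_i$ at its center $x_i$, exposed by $f_i$.*

*The measure of $\operatorname{supp}h$ and the $C^m$ norm of $h$ may be taken arbitrarily small. If $\tau\ge3$, then $h$ may be taken arbitrarily small in $C^\infty$.*

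*Proof.* For $u\in S(g)$, choose $x_u\in W$ such that $J_u=j^2u(x_u)$ has type at least $\tau$. If the type equals $\tau$, let $\theta_u$ be given by Theorem 4.1 or 5.1. If it is larger, choose $\theta_u$ so that all flat jets within $\theta_u$ of $J_u$ have type larger than $\tau$.

Take a ball $D_u\subset W$ about $x_u$ on which $|j^2u-J_u|<\theta_u$. The open sets
$$\mathcal O_u=\{u':|j^2u'-J_u|<\theta_u\text{ on }D_u\}$$
cover $S(g)$. Select a finite subcover $\mathcal O_{u_i}$, and small disjoint balls $D_i\subset D_{u_i}$.

On $D_i$ let $h$ be given by Theorem 4.1 or 5.1 if $J_{u_i}$ has type $\tau$, and let $h=0$ elsewhere. By $(\ast)$, if $h$ is small then every $u\in S(g+h)$ lies in some $\mathcal O_{u_i}$. It is then admissible on $D_i$, and the conclusion follows. Q.E.D.

### Proof of Theorem 1.1

Let $\mathcal K$ consist of all maps of norm at most $M$. Begin with $g_0$ and $W=\operatorname{int}D$. Apply Proposition 6.1 successively with $\tau=0,1,2,3,4$, each time replacing $W$ by $W\setminus\operatorname{supp}h$. We arrive at a smooth metric $g'$, as close to $g_0$ in $C^m$ as we wish, for which conclusion (ii) holds.

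Choose cutoffs $\chi_i\in C_c^\infty(\operatorname{int}D_i)$ equal to one near $x_i$, and set
$$g_t=g'+t\sum_i\chi_i|x-x_i|^{m+1/2}f_i.$$
Traps are stable, so by $(\ast)$ conclusion (ii) still holds for $S(g_t)$ when $t\neq0$ is small. Corollary 3.1 now shows that $S(g_t)=\emptyset$. By $(\ast)$ this remains true after mollifying $g_t-g_0$.

We have proven that for every $D$ and $M$ there is $h\in C_c^\infty(\operatorname{int}D)$, arbitrarily small in $C^m$, such that $g_0+h$ has no isometric immersion on $D$ of $W^{k,\infty}$ norm at most $M$.

Apply this to disjoint balls $D^{j}\not\ni0$ shrinking to the origin, with $M=j$ and $|h_j|_{C^m}\le2^{-j-2}$. The metric $g=g_0+\sum h_j$ is of class $C^m$, and is smooth away from $0$. A $C^{k-1,1}$ isometric immersion of a neighborhood of $0$ would have norm at most $j$ on $D^{j}$ for large $j$. Hence there is none.

Lastly, by $(\ast)$ these properties survive perturbations on $\mathbb R^3\setminus0$ which are small in the Whitney topology. Such perturbations extend as $C^m$ tensors across $0$. The equation $R=0$ defines a submanifold of codimension six in the space of 2-jets of metrics. By Thom's transversality theorem, we may therefore arrange that $R\ne0$ on $\mathbb R^3\setminus0$. Q.E.D.

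### Proof of Theorem 1.2

Take $k=30$. For given $D$ and $M$, we first construct $h\in C_c^\infty(\operatorname{int}D)$, arbitrarily small in $C^\infty$, and a compact set $Z\subset\operatorname{int}D$ of positive measure on which $h$ vanishes to infinite order, with the following property.

$(\ast\ast)$ *If $\gamma(u)=g_0+h$, $\|u\|_{W^{k,\infty}(D)}\le M$, and $u$ has rank three at some point of $Z$, then $u$ has an exposed trap in $D$.*

Let $\Delta_u(x)$ be the largest absolute value of a $6\times6$ determinant formed from first and second derivatives of $u$ at $x$. Rank three means that $\Delta_u(x)>0$. Start with $g^0=g_0$, an open set $W_0\Subset\operatorname{int}D$, and a ball $Z_0\subset W_0$.

Suppose that $g^{l-1}=g_0$ on an open set $W_{l-1}$ containing the compact set $Z_{l-1}$. Put
$$\mathcal K_l=\Big\{u:\ \|u\|_{W^{k,\infty}(D)}\le M,\ \max_{Z_{l-1}}\Delta_u\ge1/l\Big\}.$$
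Apply Proposition 6.1 to $\mathcal K_l$, first with $\tau=3$ and then with $\tau=4$. This produces $g^l$ such that every $u\in\mathcal K_l$ inducing $g^l$ has an exposed trap.

Obtain $W_l$ from $W_{l-1}$ by removing the supports of the two perturbations. Obtain $Z_l$ from $Z_{l-1}$ by removing an open neighborhood of these supports, of measure less than $2^{-l-1}|Z_0|$.

Choose the successive perturbations so small that $g^l$ converges in $C^\infty$ to a metric $g_0+h$ and, by $(\ast)$, the conclusion for each $\mathcal K_l$ persists in the limit. Then $Z=\bigcap Z_l$ has positive measure, and $(\ast\ast)$ holds.

Carry this out on the balls $D^j$, with $M=j$ and $|h_j|_{C^j}\le2^{-j-2}$. Then $g=g_0+\sum h_j$ is smooth. Let $u$ be a smooth isometric immersion near $0$, and suppose that $\mathcal L_uw=f$ has a smooth solution near $0$ for every smooth $f$.

For large $n$, consider the set of $f\in C^\infty(B_1)$ having a solution on $B_{1/n}$ of $W^{k,\infty}$ norm at most $n$. These sets are closed, convex and symmetric, and they cover $C^\infty(B_1)$. By Baire's theorem one of them is a neighborhood of zero. Hence there are a ball $B$ about $0$ and an integer $\ell$ such that every smooth $f$ has a solution on $B$ with
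$$\|w\|_{W^{k,\infty}(B)}\le C|f|_{C^\ell}.\tag{6.1}$$
By mollification and compactness, every $f\in C^\ell$ has a solution in $W^{k,\infty}(B)$.

Fix $j$ so large that $D^j\subset B$ and $\|u\|_{W^{k,\infty}(D^j)}\le j$, and let $Z\subset D^j$ be the set constructed above.

Suppose first that $u$ has rank three somewhere on $Z$. By $(\ast\ast)$ it has a trap at some point $x_*$, exposed by some $f_0$. Take
$$f=|x-x_*|^\beta f_0,\qquad \beta\in\tfrac12+\mathbb Z,\quad \beta>\max(k,\ell).$$
If $w$ is the corresponding solution, then $v=\mathcal Vw\in H^k$ satisfies $\mathcal Pv=\mathcal Sf$. The coefficients are smooth, so this implies (3.1), and $\rho$ may be taken as large as we please. This contradicts Theorem 3.1.

Otherwise there is $\tau\le2$ such that $u$ has rank $\tau$ on a subset of $Z$ of positive measure. Place the origin at a density point belonging to this subset. The wedge products of $4+\tau$ first and second derivatives of $u$ are smooth and vanish on the subset, so they vanish to infinite order at this point. Thus Lemma 5.1 applies to $P=u$ with any $N$. Solving $\mathcal L_uw=F_\lambda$ with the bound (6.1), we find
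$$cr^3\le\Big|\int\sigma\cdot\mathcal L_uw\Big|=2\Big|\int\partial_i(\sigma^{ij}\partial_ju)\cdot w\Big|\le Cr^{3+N}\lambda^\ell.$$
For large $N$ this fails as $\lambda\to\infty$. Q.E.D.

## 7. Appendix

We recall the facts used from Bony [1] (see also Métivier [16]). For noninteger $\rho>1$, the class $\Sigma^l_\rho$ consists of sums $a_l+a_{l-1}+\dots+a_{l-[\rho]}$. Here $a_{l-j}$ is smooth and homogeneous of degree $l-j$ in $\xi\neq0$, and is of class $C^{\rho-j}$ in $x$. The symbols $a\#b$ and $a^*$ are given by the usual expansions, truncated accordingly. For smooth differential operators, $T_{\mathcal Q}-\mathcal Q$ is smoothing.

**(A1)** For $a\in\Sigma^l_\rho$ and $b\in\Sigma_\rho^{l'}$, the operator $T_a$ has order $l$ on all Sobolev spaces. The operators $T_aT_b-T_{a\#b}$ and $T_a^*-T_{a^*}$ have orders $l+l'-\rho$ and $l-\rho$. Elliptic symbols have microlocal inverses for $\#$. The corresponding estimates hold uniformly for bounded families of nonhomogeneous symbols.

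**(A2)** If $v\in H^k$ is microlocally $H^\ell$ at a point and $\ell\le k+\rho$, then $T_av$ is microlocally $H^{\ell-l}$ there. If $f_1,f_2\in W^{k-1,\infty}$ have compact support, then $f_1f_2-T_{f_1}f_2-T_{f_2}f_1\in H^{2k-4}$.

**(A3)** ([1, §6].) Let $q\in\Sigma^1_\rho$, $\rho>2$, have real principal symbol. Let $v\in H^k$ and $\ell\le k+\rho-2$. If $T_qv$ is microlocally $H^\ell$ along a compact null bicharacteristic arc, and $v$ is microlocally $H^\ell$ at one point of the arc, then $v$ is microlocally $H^\ell$ along the whole arc.

**(A4)** Let $\mathcal Q$ be a differential operator with symbol in $\Sigma_\rho^1$. If $\widehat\sigma$ is supported in an annulus $|\xi|\sim\lambda$, then the spectrum of $T_{\mathcal Q}^*\sigma$ lies in a comparable annulus, and
$$\|T^*_{\mathcal Q}\sigma-\mathcal Q^*\sigma\|_{L^2}\le C\lambda^{1-\rho}\|\sigma\|_{L^2}.$$

The next lemma is the radial estimate in the form required in §3. Its proof is the standard commutator argument (compare [5, Appendix E] and [7]).

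**Lemma 7.1.** *Let $q\in\Sigma^1_\rho$, $\rho>5$, have real principal symbol $p$, and let $s$ be the principal symbol of $(q-q^*)/2\mathrm i$. Suppose that $V=V_\pm$ and $\Lambda$ satisfy (T2) and (T3). Let $v\in H^k$ and $\ell\le k+\rho-2$. If $T_qv$ is microlocally $H^\ell$ on $\{V\le1\}$, then $v$ is microlocally $H^\ell$ on $\{V\le1/4\}$.*

*Proof.* Suppose that $v$ is microlocally $H^{t-1/2}$ on $\{V\le c\}$, where $k\le t\le\ell$ and $1/4<c\le1$. It suffices to show that $v$ is $H^t$ on $\{V\le c'\}$ for every $c'\in(1/4,c)$, since finitely many such steps give the result.

Fix $c'<c_1<c_2<c$. Replace $v$ by $\Theta v$, where $\Theta$ is a classical operator of order zero, microsupported in $\{V<c\}$ and equal to the identity near $\{V\le c_2\}$. Now $v\in H^{t-1/2}$ globally. By (A2), $T_qv$ is still microlocally $H^t$ on $\{V\le c_2\}$.

Choose a nonincreasing smooth $\chi\geq 0$, equal to one on $(-\infty,c_1]$ and supported in $(-\infty,c_2)$, with $\sqrt{-\chi\chi'}$ smooth. For $0<\epsilon<1$ put
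$$b=\chi(V)\Lambda^t(1+\epsilon\Lambda)^{-1},\qquad \vartheta=\frac{\epsilon\Lambda}{1+\epsilon\Lambda}\in[0,1].$$
Since $t-\vartheta\ge2$, conditions (T2) and (T3) allow us to write
$$\mp(bH_pb+sb^2)=b_1^2+b_2^2,$$
where
$$b_1=b\,\big[\mp\big((t-\vartheta)H_p\log\Lambda+s\big)\big]^{1/2},\qquad b_2=\frac{\Lambda^t}{1+\epsilon\Lambda}\sqrt{-\chi\chi'(V)}\,\sqrt{\pm H_pV}.$$
These symbols have order $t$ and class $C^{\rho-1}$ in $x$, uniformly in $\epsilon$. The factor multiplying $b$ in $b_1$ is bounded below by a positive constant.

For fixed $\epsilon$ the symbol $b$ has order $t-1$, so all the following pairings are defined. By (A1), with constants independent of $\epsilon$,
$$\mp\operatorname{Im}(T_bT_qv,T_bv)=\|T_{b_1}v\|^2+\|T_{b_2}v\|^2+O(\|v\|^2_{H^{t-1/2}}),$$
$$\|T_bv\|\le C\|T_{b_1}v\|+C\|v\|_{H^{t-1}}.$$
Also $\|T_bT_qv\|$ is bounded uniformly in $\epsilon$, by (A2). The Schwarz inequality therefore bounds $\|T_bv\|$ uniformly. Letting $\epsilon\to0$ shows that $v$ is microlocally $H^t$ on $\{V\le c'\}$. Q.E.D.

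## References

[1] J.-M. Bony, *Calcul symbolique et propagation des singularités pour les équations aux dérivées partielles non linéaires*, Ann. Sci. École Norm. Sup. (4) **14** (1981), 209–246.

[2] R. Bryant, P. Griffiths, & D. Yang, *Characteristics and existence of isometric embeddings*, Duke Math. J. **50** (1983), 893–994.

[3] É. Cartan, *Sur la possibilité de plonger un espace riemannien donné dans un espace euclidien*, Ann. Soc. Polon. Math. **6** (1927), 1–7.

[4] G.-Q. Chen, J. Clelland, M. Slemrod, D. Wang, & D. Yang, *Isometric embedding via strongly symmetric positive systems*, arXiv:1502.04356.

[5] S. Dyatlov, & M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, Providence, RI, 2019.

[6] J. Goodman, & D. Yang, *Local solvability of nonlinear partial differential equations of real principal type*, manuscript, 1988.

[7] Y. Guedes Bonthonneau, C. Guillarmou, & T. de Poyferré, *A paradifferential approach for hyperbolic dynamical systems and applications*, arXiv:2103.15397.

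[8] Q. Han, & M. Khuri, *On the local isometric embedding in $\mathbb R^3$ of surfaces with Gaussian curvature of mixed sign*, Comm. Anal. Geom. **18** (2010), 649–704.

[9] Q. Han, & M. Khuri, *The linearized system for isometric embeddings and its characteristic variety*, Adv. Math. **230** (2012), 263–293.

[10] M. Janet, *Sur la possibilité de plonger un espace riemannien donné dans un espace euclidien*, Ann. Soc. Polon. Math. **5** (1926), 38–43.

[11] C.-S. Lin, *The local isometric embedding in $\mathbb R^3$ of 2-dimensional Riemannian manifolds with nonnegative curvature*, J. Differential Geom. **21** (1985), 213–230.

[12] C.-S. Lin, *The local isometric embedding in $\mathbb R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly*, Comm. Pure Appl. Math. **39** (1986), 867–887.

[13] Z. Long, *Smooth local isometric embeddings in dimension four*, arXiv:2611.10598.

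[14] Y. Luo, & Q. Wang, *A smooth metric without local $C^2$ isometric immersions in $\mathbb R^3$*, arXiv:2612.41924.

[15] R. Melrose, *Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces*, in Spectral and Scattering Theory, Dekker, New York, 1994, 85–130.

[16] G. Métivier, *Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems*, Edizioni della Normale, Pisa, 2008.

[17] J. D. Moore, *Isometric immersions of space forms in space forms*, Pacific J. Math. **40** (1972), 157–166.

[18] N. Nadirashvili, & Y. Yuan, *Counterexamples for local isometric embedding*, arXiv:math/0208127.

[19] G. Nakamura, & Y. Maeda, *Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces*, Trans. Amer. Math. Soc. **313** (1989), 1–51.

[20] OpenAI, *A smooth metric with no local isometric immersion into three-space*, preprint, 2026.

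[21] A. Pogorelov, *An example of a two-dimensional Riemannian metric not admitting a local realization in $E_3$*, Dokl. Akad. Nauk SSSR **198** (1971), 42–43.

[22] T. Poole, *The local isometric embedding problem for 3-dimensional Riemannian manifolds with cleanly vanishing curvature*, Comm. PDE **35** (2010), 1802–1826.

[23] L. Schlaefli, *Nota alla memoria del Sig. Beltrami, Sugli spazii di curvatura constante*, Ann. di Mat. (2) **5** (1873), 170–193.

[24] A. Vasy, *Microlocal analysis of asymptotically hyperbolic and Kerr–de Sitter spaces*, Invent. Math. **194** (2013), 381–513.

[25] W. Yang, & Y. Wang, *Smooth local isometric and conformal embeddings in optimal dimension*, preprint, hexagon:2610.00378, 2026.
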